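\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{unremark}{Remark}
\numberwithin{equation}{section}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\ee{\varepsilon}
\def\one{{\bf 1}}
\def\tree{{\mathcal T}}
\def\gs{{\gamma_*}}
\newenvironment{pf}[1][Proof]{\par\noindent{\sc #1:}}{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
{\large\bf The longest increasing subsequence of a stable permuton}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract:}
A stable permuton is built from a stable tree of index $\delta\in(1,2)$
whose branch points carry independent copies of a random permuton $\nu$.
For every $\delta$ and $\nu$, we show that the longest increasing
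subsequence of an $n$-point sample has length $n^{\alpha+o(1)}$ almost
surely, and we identify $\alpha$ in terms of a heavy-tailed last passage
time. Under an integrability condition, the length divided by $n^\alpha$
converges in probability to a positive finite limit. When $\nu$ is the
increasing diagonal with probability $p$ and the decreasing diagonal
otherwise, the exponent solves
$\Gamma(1-\frac1{\delta\alpha})^\delta/\Gamma(1-\frac1\alpha)=(p-1)/p$.
In contrast to the Brownian case, the exponent depends on more than the
density of inversions of $\nu$.

\section{Introduction}
\label{sec:intro}

The longest increasing subsequence (LIS) of $n$ independent uniform points
in a square has length asymptotic to $2\sqrt n$~\cite{LS,VK}. Other powers
of $n$ appear when the points are drawn from the singular random measures
that arise as limits of structured permutations. Bassino et
al.~\cite{universal} studied these limits for substitution-closed families
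of permutations. Apart from a degenerate regime, they found two kinds of
limit: the Brownian separable permutons and the stable permutons.
See~\cite{BFW} for a survey of permutons.

The LIS problem for the Brownian family has been solved. The LIS was shown
to be sublinear in~\cite{sublinear}, and Borga, Da Silva and
Gwynne~\cite{BDG} bounded it between two powers of $n$. Adhikari, Borga,
Budzinski, Da Silva and S\'enizergues~\cite{ABBDS} then proved that for the
Brownian permuton of parameter $p$, the LIS divided by $n^{\alpha_B(p)}$
converges almost surely to a nondegenerate limit. Here $\alpha_B(p)$ is the
root in $(1/2,1)$ of
\begin{equation}\label{eq:brownian}
\frac{1}{4^{1/(2\alpha)}\sqrt\pi}\,
\frac{\Gamma(\frac12-\frac1{2\alpha})}{\Gamma(1-\frac1{2\alpha})}
=\frac p{p-1}\,,
\end{equation}
so that $\alpha_B(1/2)\approx0.8152$. For the stable family, as far as we
know, even the existence of an exponent has been open. A branch point of the
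Brownian tree either adds two lengths or takes the larger one. A branch
point of the stable tree has infinitely many branches, arranged by an
arbitrary permuton $\nu$, and poses a last passage problem of its own.

We determine the exponent for every stable permuton. We also prove a scaling
limit under an integrability condition, which we verify when $\nu$ is
Lebesgue measure, when $\nu$ is a randomly chosen diagonal, and for any
nontrivial $\nu$ when the index is close to $2$.

As in~\cite{ABBDS}, we study the tail of the LIS of an unconditioned
critical tree. Comparing an LIS recursion with power functions, by
induction, is a technique used by Pemantle and Peres~\cite{PP}, who apply it
to expectations. Our recursion is an exact and monotone equation for tails,
so the upper and lower comparisons meet. The last passage time that appears
is, for Lebesgue $\nu$, the one introduced by Hambly and Martin~\cite{HM}.

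Section~\ref{sec:def} defines the model and states the results.
Section~\ref{sec:prelim} derives the equation for the tail. The lower and
upper bounds on the exponent are proved in Sections~\ref{sec:lower}
and~\ref{sec:upper}, and the scaling limit in Section~\ref{sec:limit}.
Section~\ref{sec:examples} treats the examples, and Section~\ref{sec:questions}
lists what remains open.

\section{Definitions and results}
\label{sec:def}

\subsection{Chains}

A {\bf permuton} is a probability measure on $[0,1]^2$ with uniform
marginals. A {\bf sample} from a random permuton $\nu$ is a sequence
$Z_1,Z_2,\ldots$ which, given $\nu$, is IID with law $\nu$. A {\bf chain} is
a finite set of indices whose points are pairwise comparable in the
coordinatewise order. For a finite or infinite sequence of nonnegative
weights, let
$$H(w_1,w_2,\ldots):=\sup\Big\{\sum_{i\in C}w_i : C\mbox{ a chain}\Big\}\,,$$
with value $0$ on the empty sequence. The random functional $H$ is monotone,
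homogeneous and subadditive. Its arguments will always be independent of
$(\nu,Z)$.

Let $p(\nu)$ be the conditional probability, given $\nu$, that $Z_1$ and
$Z_2$ are comparable, and let $p:=\E p(\nu)$. We assume throughout that
$0<p<1$. In the two excluded cases all the permutations below are monotone.

\subsection{Stable permutons}

Fix $\delta\in(1,2)$ and let $c_\delta:=\Gamma(2-\delta)/(\delta-1)
=-\Gamma(1-\delta)$. Let $\tree$ be the critical Galton--Watson tree with
offspring generating function $\phi(s):=s+(1-s)^\delta/\delta$. Its
offspring probabilities are $\pi_0=1/\delta$, $\pi_1=0$ and
\begin{equation}\label{eq:mix}
\pi_d=\frac{\Gamma(d-\delta)}{c_\delta\,d!}
=\frac1{c_\delta}\int_0^\infty e^{-\lambda}\frac{\lambda^d}{d!}\,
\lambda^{-1-\delta}\,d\lambda\,,\qquad d\ge2\,.
\end{equation}
Let $N$ be its number of leaves. Conditioning on the first generation gives
\begin{equation}\label{eq:N}
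\E s^N=1-(1-s)^{1/\delta}\,,\qquad\mbox{hence}\qquad
\P(N=n)\sim c\,n^{-1-1/\delta}\,.
\end{equation}
Here and below $c$ and $C$ denote positive finite constants that may change
from line to line.

Give each internal vertex an independent copy of $(\nu,Z)$. Assign to each
leaf the permutation of size one. The permutation of a vertex with $d$
children is obtained from its points $Z_1,\ldots,Z_d$ by replacing $Z_i$
with a very small copy of the diagram of the permutation of child $i$.
The root then carries a permutation of size $N$.

We use one fact from~\cite{universal}. There is a random permuton $\mu$, the
{\bf $\delta$-stable permuton driven by $\nu$}, such that for every $n$ the
permutation formed by the first $n$ points of a sample from $\mu$ has the law
of the root permutation given $N=n$. (The tree $\tree$ given $N=n$ is the
$n$-leaf marginal of the stable tree~\cite{DL}.)

Let $L_n$ be the length of the LIS of the first $n$ points of a sample from
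$\mu$, with $L_0:=0$. This is nondecreasing in $n$. Let $L$ be the length of
the LIS of the root permutation of the unconditioned tree. If the root is a
leaf then $L=1$. If it has $D\ge2$ children then
\begin{equation}\label{eq:rec}
L=H\big(L^{(1)},\ldots,L^{(D)}\big)\,,
\end{equation}
where the values $L^{(i)}$ at the children are independent copies of $L$.

\subsection{Main results}

Let $\xi_1<\xi_2<\cdots$ be the points of a rate one Poisson process on
$(0,\infty)$. For $\gamma>0$ define
$$T_\gamma:=H\big(\xi_1^{-1/\gamma},\xi_2^{-1/\gamma},\ldots\big)\,,\qquad
\Phi(\gamma):=\E\big[T_\gamma^{\delta\gamma}-\xi_1^{-\delta}\big]\in[0,\infty]\,.$$
The quantity inside the expectation is nonnegative because
$T_\gamma\ge\xi_1^{-1/\gamma}$. Set
\begin{equation}\label{eq:alpha}
\gs:=\sup\{\gamma:\Phi(\gamma)\le c_\delta\}\,,\qquad
\alpha:=\frac1{\delta\gs}\,.
\end{equation}

\begin{thm}\label{th:main}
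For every $\delta\in(1,2)$ and every random permuton $\nu$ with $0<p<1$, we
have $1-1/\delta\le\alpha<1$ and
$$\frac{\log L_n}{\log n}\to\alpha\qquad\mbox{almost surely.}$$
\end{thm}

Call the pair $(\delta,\nu)$ {\bf regular} if $\Phi(\gamma')<\infty$ for some
$\gamma'>\gs$.

\begin{thm}\label{th:limit}
If $(\delta,\nu)$ is regular, then $\gs$ is the unique solution of
$\Phi(\gamma)=c_\delta$, and $L_n/n^\alpha$ converges in probability to a
random variable $X$. This variable is a measurable function of $\mu$, and
$0<X<\infty$ almost surely.
\end{thm}

\begin{thm}\label{th:examples}
\begin{enumerate}[(i)]
\item Let $\nu$ be uniform on the increasing diagonal with probability $p$
and uniform on the decreasing diagonal otherwise. Then $(\delta,\nu)$ is
regular for every $\delta$, and $\alpha$ is the unique root in $(1/\delta,1)$ of
\begin{equation}\label{eq:explicit}
\frac{\Gamma\big(1-\frac1{\delta\alpha}\big)^\delta}{\Gamma\big(1-\frac1\alpha\big)}
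=\frac{p-1}p\,.
\end{equation}
\item Let $\nu$ be Lebesgue measure. Then $(\delta,\nu)$ is regular for every
$\delta$, and $\alpha\to1/2$ as $\delta\downarrow1$.
\item For any fixed $\nu$, the pair $(\delta,\nu)$ is regular when $\delta$ is
close enough to $2$, and $\alpha\to\alpha_B(p)$ as $\delta\uparrow2$.
\end{enumerate}
\end{thm}

\begin{unremark}
Lebesgue measure and a fair choice of diagonal both have $p=1/2$. As
$\delta\downarrow1$ their exponents tend to $1/2$ and to $1$ respectively.
Thus $\alpha$ is not a function of $\delta$ and $p$ alone.
\end{unremark}

\section{Preliminary results}
\label{sec:prelim}

\subsection{The function $\Phi$}

When $\gamma$ is fixed, write $w_i:=\xi_i^{-1/\gamma}$,
$\Sigma:=\sum_iw_i$, $r:=\delta\gamma$ and $\beta:=\delta-1/\gamma$.
For $n\ge2$ the ratio $\xi_1/\xi_n$ is a Beta$(1,n-1)$ variable independent
of $\xi_n$. Since $w_1^{r-1}w_n=(\xi_1/\xi_n)^{-\beta}\xi_n^{-\delta}$, we get
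\begin{equation}\label{eq:moments}
\E w_n^r=\frac{\Gamma(n-\delta)}{\Gamma(n)}\,,\qquad
\E\big[w_1^{r-1}w_n\big]=\frac{\Gamma(1-\beta)\,\Gamma(n-\delta)}{\Gamma(n-\beta)}
\quad(\beta<1)\,.
\end{equation}
These are of order $n^{-\delta}$ and $n^{-1/\gamma}$ respectively. The second
expectation is infinite when $\beta\ge1$.

\begin{lem}\label{lem:sum}
For $0<\gamma<1$,
$$\Phi_+(\gamma):=\E\big[\Sigma^r-w_1^r\big]
=c_\delta\left(1-\frac{\Gamma(1-\gamma)^\delta}{\Gamma(1-\delta\gamma)}\right)<\infty\,.$$
\end{lem}

\begin{pf}
The variable $\Sigma$ is positive stable, with
$\E e^{-t\Sigma}=\exp(-\Gamma(1-\gamma)t^\gamma)$. The formula for the
moments of a positive stable law gives, for $0<z<\gamma$,
$$z\int_0^\infty x^{z-1}\,\P(w_1\le x<\Sigma)\,dx=\E[\Sigma^z-w_1^z]
=\Gamma\Big(1-\frac z\gamma\Big)
\left(\frac{\Gamma(1-\gamma)^{z/\gamma}}{\Gamma(1-z)}-1\right).$$
The last factor vanishes at $z=\gamma$, so the right side is analytic in the
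strip $0<\Re z<2\gamma$. Landau's theorem~\cite[Chapter II]{widder} says that
the Mellin transform of a nonnegative function is singular at each finite
endpoint of its real interval of convergence. The identity therefore holds
for $0<z<2\gamma$. Take $z=\delta\gamma$.
\end{pf}

\begin{lem}\label{lem:Phi}
The function $\Phi$ is convex and left-continuous, and $\Phi(\gamma)/\gamma$
is nondecreasing. Moreover $1/\delta<\gs\le1/(\delta-1)$, with
$\Phi<c_\delta$ on $(0,\gs)$ and $\Phi>c_\delta$ on $(\gs,\infty)$.
In the regular case $\Phi(\gs)=c_\delta$.
\end{lem}

\begin{pf}
For a nonempty chain $C$, the function
$\gamma\mapsto\gamma\log\sum_{i\in C}\xi_i^{-1/\gamma}$ is continuous,
nondecreasing and convex. Taking the supremum over $C$ and exponentiating
shows that $T_\gamma^{\delta\gamma}$ is nondecreasing, convex and
left-continuous. The same then holds for $\Phi$. On $(0,1)$ we have
$\Phi\le\Phi_+$, so $\Phi$ is finite and continuous there and $\Phi(0+)=0$.
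By convexity $\Phi(\gamma)/\gamma$ is nondecreasing. This gives
$\Phi<c_\delta$ on $(0,\gs)$, while $\Phi>c_\delta$ on $(\gs,\infty)$ by
definition.

If $\gamma<1$ and $Z_1,Z_2$ are incomparable, then $T_\gamma\le\Sigma-w_2$.
Hence $\Phi(1/\delta)<\Phi_+(1/\delta)=c_\delta$, and $\gs>1/\delta$ by
continuity. If $r\ge1$ and $Z_1,Z_2$ are comparable, then
$T_\gamma^r-w_1^r\ge rw_1^{r-1}w_2$. Hence
\begin{equation}\label{eq:infinite}
\Phi(\gamma)=\infty\quad\mbox{for }\gamma\ge1/(\delta-1)\,,
\end{equation}
which gives the upper bound on $\gs$. In the regular case $\Phi$ is finite
and convex near $\gs$, so it is continuous there.
\end{pf}

\subsection{An equation for the tail}

A {\bf profile} is a nondecreasing function $h:(0,1)\to[0,1]$. For
$0<s<\xi_1$ let
$$H_h(s):=H\big(h(s/\xi_1),h(s/\xi_2),\ldots\big)\,,$$
which is nondecreasing in $s$. Let $S_h$ be the infimum of those $s<\xi_1$
for which $H_h(s)\ge1$, or $\xi_1$ if there are none. Define
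\begin{equation}\label{eq:J}
J(h):=\E\big[S_h^{-\delta}-\xi_1^{-\delta}\big]
=\delta\int_0^\infty\P\big(s<\xi_1,\ H_h(s)\ge1\big)\,s^{-1-\delta}\,ds\,.
\end{equation}
Then $J$ is monotone in $h$. We use the test profiles
$$h_\gamma(\rho):=\rho^{1/\gamma}\,,\qquad
h_{\gamma,\theta}(\rho):=\rho^{1/\gamma}\,\one\{\rho^{1/\gamma}\ge\theta\}\,,
\qquad0<\theta<1\,.$$
Since $H_{h_\gamma}(s)=s^{1/\gamma}T_\gamma$, we have
$S_{h_\gamma}=T_\gamma^{-\gamma}$ and $J(h_\gamma)=\Phi(\gamma)$.
Chains are finite, so $S_{h_{\gamma,\theta}}\downarrow S_{h_\gamma}$ as
$\theta\downarrow0$. Also $S_h\le S_{h(\cdot/K)}\le KS_h$ for $K>1$.
By monotone convergence,
\begin{equation}\label{eq:approx}
\lim_{\theta\downarrow0}J(h_{\gamma,\theta})=\Phi(\gamma)\,,\qquad
\lim_{K\downarrow1}J\big(h(\cdot/K)\big)=J(h)\,.
\end{equation}

Let $Y\ge0$ be a random variable with tail $v(y):=\P(Y\ge y)$, and let $x>0$
satisfy $v(x)>0$. The {\bf profile of $Y$ at $x$} is
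$$h(\rho):=\sup\{y\in(0,1]:v(xy)\ge v(x)/\rho\}\,,\qquad\sup\emptyset:=0\,.$$
Directly from this definition, for $K\ge1$,
\begin{align}
v(xy)\le v(x)\,y^{-\gamma}\ \mbox{ for all }y\in(0,1]
&\quad\Longrightarrow\quad h\le h_\gamma\,,\label{eq:above}\\
v(xy)\ge v(x)\,y^{-\gamma}/K\ \mbox{ for all }y\in[\theta,1]
&\quad\Longrightarrow\quad h\ge h_{\gamma,\theta}(\cdot/K)\,.\label{eq:below}
\end{align}

\begin{pr}\label{pr:identity}
Let $Y_1,Y_2,\ldots$ be independent copies of $Y$, let $D$ be independent
with law $(\pi_d)$, and let $h$ be the profile of $Y$ at $x$. Then
$$\P\big(H(Y_1,\ldots,Y_D)\ge x\big)
=v(x)+\frac{v(x)^\delta}\delta\left(\frac{J(h)}{c_\delta}-1\right).$$
\end{pr}

\begin{pf}
The probability that $Y_i\ge x$ for some $i\le D$ is
$1-\phi(1-v(x))=v(x)-v(x)^\delta/\delta$. It remains to compute the
probability that all weights are less than $x$ while $H\ge x$. This event
needs at least two weights. By~\eqref{eq:mix} its probability is
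$c_\delta^{-1}\int_0^\infty g(\lambda)\lambda^{-1-\delta}\,d\lambda$, where
$g(\lambda)$ is the probability of the same event with a Poisson$(\lambda)$
number of weights.

Let $Q(a):=\sup\{y>0:v(y)\ge a\}$. As $v$ is left-continuous, $Q(a)\ge y$ is
equivalent to $a\le v(y)$, for $y>0$. Up to zero weights, the Poisson
collection in decreasing order has the law of $(Q(\xi_i/\lambda))_i$.
Sorting does not affect the law of $H$, because the $Z_i$ are exchangeable.
Put $s=\lambda v(x)$. All weights are less than $x$ exactly when $s<\xi_1$,
and then $Q(\xi_i/\lambda)=x\,h(s/\xi_i)$. Thus
$g(\lambda)=\P(s<\xi_1,\ H_h(s)\ge1)$. By~\eqref{eq:J} the required
probability is $v(x)^\delta J(h)/(\delta c_\delta)$.
\end{pf}

From now on let
$$u(x):=\P(L\ge x)\,.$$
This is positive for all $x$, because $p>0$ and $\pi_2>0$.
Proposition~\ref{pr:identity} and the recursion~\eqref{eq:rec} give
\begin{equation}\label{eq:key}
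J(h)=c_\delta\qquad\mbox{whenever $h$ is the profile of $L$ at some $x>1$.}
\end{equation}

\subsection{Fixing the number of leaves}

\begin{lem}\label{lem:transfer}
For all $n\ge1$ and $x>0$,
$$\P(L_n\ge x)\le C\,n^{1/\delta}u(x)\,,\qquad
\P(L_n<x)\le C\exp\big(-n\,u(x)^\delta/5\big)\,.$$
\end{lem}

\begin{pf}
Write $u=u(x)$. Monotonicity of $L_n$ gives $u\ge\P(N\ge n)\,\P(L_n\ge x)$,
and the first inequality follows from~\eqref{eq:N}.

For the second, let $z:=1+u^\delta$. We claim that
\begin{equation}\label{eq:exp}
\E\big[(z^N-1)\,\one\{L<x\}\big]\le u\,.
\end{equation}
Let $A_k$ be the event that $L<x$ and $\tree$ has height less than $k$. Put
$a_k:=\P(A_k)\le1-u$ and $b_k:=\E[(z^N-1)\one_{A_k}]$, so that $b_0=0$.
On $A_{k+1}$, the subtree of each child of the root satisfies $A_k$.
If $b_k\le u$, then since $z^N-1\ge0$ and $\phi$ is increasing and convex,
$$b_{k+1}\le(z-1)\pi_0+\phi(a_k+b_k)-\phi(a_k)
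\le\frac{u^\delta}\delta+\phi(1)-\phi(1-u)=u\,.$$
Induction and monotone convergence prove~\eqref{eq:exp}.

Restricting~\eqref{eq:exp} to the event $n/2\le N\le n$ gives
$$(z^{n/2}-1)\,\P(n/2\le N\le n)\,\P(L_n<x)\le u\,.$$
With $y:=nu^\delta$, this yields $\P(L_n<x)\le Cy^{1/\delta}/(e^{y/4}-1)$.
The lemma follows for $y\ge1$, and it is trivial for $y<1$.
\end{pf}

\section{Proof of the lower bound}
\label{sec:lower}

Equation~\eqref{eq:key} yields a minimum principle for the tail.

\begin{lem}\label{lem:min}
Suppose that $J(h_{\gamma,\theta})>c_\delta$. Then for all $x_1\ge x_0\ge1$,
$$x_1^\gamma\,u(x_1)\ge\inf_{\theta x_0\le y\le x_0}y^\gamma u(y)\,.$$
\end{lem}

\begin{pf}
Let $g(y):=y^\gamma u(y)$. By~\eqref{eq:approx} there is $K>1$ with
$J(h_{\gamma,\theta}(\cdot/K))>c_\delta$. For every $x>1$ we must have
$$g(x)>K\inf_{[\theta x,x]}g\,,$$
since otherwise~\eqref{eq:below} would contradict~\eqref{eq:key}.
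Let $m>0$ be the infimum of $g$ over $[\theta x_0,x_1]$. Then $g>Km$ on
$(x_0,x_1]$, so $m$ is also the infimum over $[\theta x_0,x_0]$.
\end{pf}

\begin{pf}[Proof of the lower bound in Theorem~\ref{th:main}]
Fix $\gamma>\gs$. Then $\Phi(\gamma)>c_\delta$, so by~\eqref{eq:approx} the
hypothesis of Lemma~\ref{lem:min} holds for some $\theta$. Taking $x_0=1$
gives $u(x)\ge\theta^\gamma x^{-\gamma}$ for $x\ge1$. For
$0<a<1/(\delta\gamma)$, Lemma~\ref{lem:transfer} now gives
$$\P(L_n<n^a)\le C\exp\big(-c\,n^{1-a\delta\gamma}\big)\,,$$
which is summable in $n$. Apply the Borel--Cantelli lemma and let
$\gamma\downarrow\gs$ to get $\liminf\log L_n/\log n\ge\alpha$ almost surely.
\end{pf}

\section{Proof of the upper bound}
\label{sec:upper}

In this direction the comparison holds with constant one.

\begin{lem}\label{lem:max}
For all $x>0$ we have $u(x)\le x^{-\gs}$.
\end{lem}

\begin{pf}
Since $u(x)=u(\lceil x\rceil)$, it suffices to show that $k^\gamma u(k)\le1$
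for every $\gamma<\gs$ and every integer $k\ge1$. Suppose that $k$ is the
first integer at which this fails. Then $k\ge2$. For $y\in(0,1]$ and
$j:=\lceil ky\rceil\le k$ we have
$$u(ky)=u(j)\le u(k)\,(k/j)^\gamma\le u(k)\,y^{-\gamma}\,.$$
By~\eqref{eq:above}, the profile $h$ of $L$ at $k$ satisfies
$J(h)\le\Phi(\gamma)<c_\delta$. This contradicts~\eqref{eq:key}.
\end{pf}

\begin{pf}[Proof of the upper bound in Theorem~\ref{th:main}]
Lemmas~\ref{lem:transfer} and~\ref{lem:max} give
\begin{equation}\label{eq:tight}
\P(L_n\ge y\,n^\alpha)\le C\,y^{-\gs}\,,\qquad y>0\,.
\end{equation}
Take $y=n^\ee$, apply the Borel--Cantelli lemma along powers of two, and use
monotonicity of $L_n$ in between. This proves
$\limsup\log L_n/\log n\le\alpha$ almost surely. The stated range of $\alpha$
comes from Lemma~\ref{lem:Phi}.
\end{pf}

\section{The scaling limit}
\label{sec:limit}

In this section $(\delta,\nu)$ is regular. We write $\gamma$ for $\gs$, fix
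$\gamma'>\gamma$ with $\Phi(\gamma')<\infty$, and set
$$f(x):=x^\gamma u(x)\le1\,.$$
Note that $T_\gamma$ and $T_{\gamma'}$ are almost surely finite. We first
show that $f$ has a positive limit. We then compare $L$ with the LIS of a
random subset of the leaves.

\subsection{Convergence of the tail}

We need a rate in the first limit of~\eqref{eq:approx}.

\begin{lem}\label{lem:trunc}
For $\gamma\le\gamma_1<\gamma'$ and $0<\theta<1$,
$$J(h_{\gamma_1,\theta})\ge\Phi(\gamma_1)-\theta^{1-\gamma_1/\gamma'}\,\Phi(\gamma')\,.$$
\end{lem}

\begin{pf}
Let $h:=h_{\gamma_1,\theta}$ and $\eta:=\theta^{1-\gamma_1/\gamma'}$.
Where $h_{\gamma_1}<\theta$ we have $h_{\gamma_1}\le\eta h_{\gamma'}$, and
elsewhere $h_{\gamma_1}=h\le h_{\gamma'}$. So everywhere
\begin{equation}\label{eq:convex}
h_{\gamma_1}\le(1-\eta)h+\eta h_{\gamma'}\,.
\end{equation}
Let $S:=S_{h_{\gamma_1}}$ and $S':=S_{h_{\gamma'}}$, so that
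$0<S'\le S\le S_h$. We claim that
\begin{equation}\label{eq:S}
S^{-\delta}\le(1-\eta)S_h^{-\delta}+\eta\,(S')^{-\delta}\,.
\end{equation}
This is clear if $S=S_h$. Otherwise, for $S<s<S_h$ we have
$$H_h(S)\le(S/s)^{1/\gamma_1}H_h(s)\le(S/s)^{1/\gamma'}\,.$$
Let $s\uparrow S_h$, and use~\eqref{eq:convex} and the subadditivity of $H$:
$$1=H_{h_{\gamma_1}}(S)\le(1-\eta)(S/S_h)^{1/\gamma'}+\eta\,(S/S')^{1/\gamma'}\,.$$
Raising this to the power $\delta\gamma'>1$ and applying Jensen's inequality
gives~\eqref{eq:S}. Subtract $\xi_1^{-\delta}$ from both sides
of~\eqref{eq:S} and take expectations.
\end{pf}

\begin{lem}\label{lem:persist}
For every $\eta>0$ there is $\theta\in(0,1)$ such that for all $b\ge1$,
$$\inf_{[b,\infty)}f\ge(1-\eta)\inf_{[\theta b,b]}f\,.$$
In particular $f$ is bounded away from zero on $[1,\infty)$.
\end{lem}

\begin{pf}
By Lemma~\ref{lem:Phi}, $\Phi(\gamma+\ee)\ge c_\delta(1+\ee/\gamma)$. Put
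$\ee_j:=j^{-2}$ and $\theta_j:=j^{-A}$, where $A:=3/(1-\gamma/\gamma')$.
Lemma~\ref{lem:trunc} shows that $J(h_{\gamma+\ee_j,\theta_j})>c_\delta$ for
all $j$ at least some $j_0$.

Fix an integer $k\ge\max(j_0,A)$, and let $x_j:=be^{j-k}$ for $j\ge k$.
Lemma~\ref{lem:min}, with exponent $\gamma+\ee_j$, gives
$$\inf_{[x_j,x_{j+1}]}f\ge(\theta_j/e)^{\ee_j}\inf_{[\theta_jx_j,x_j]}f\,.$$
The sequence $\theta_jx_j$ is increasing for $j\ge A$, so by induction
$$\inf_{[b,\infty)}f\ge
\exp\Big(-\sum_{j\ge k}\frac{1+A\log j}{j^2}\Big)\inf_{[\theta_kb,b]}f\,.$$
The series converges. Choose $k$ large and $\theta=\theta_k$.
\end{pf}

\begin{lem}\label{lem:strict}
If a profile $h$ satisfies $h\le h_\gamma$ and $h\ne h_\gamma$, then
$J(h)<c_\delta$.
\end{lem}

\begin{pf}
As $h$ is nondecreasing, there are $b\in(0,1/2)$ and a nondegenerate compact
interval $I_1\subset(0,1)$ on which $h\le h_\gamma-2b$. After shrinking
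$I_1$, we may choose a second such interval $I_2\subset(0,1)$, disjoint from
$I_1$ and with no condition on $h$, so that
$$1<h_\gamma(\rho_1)+h_\gamma(\rho_2)<1+b\qquad
\mbox{for all }\rho_1\in I_1,\ \rho_2\in I_2\,.$$
Given $\nu$, the pairs $(s/\xi_i,Z_i)$ form a Poisson process. Consider the
following event: each of $I_1$ and $I_2$ contains exactly one of the numbers
$s/\xi_i$; the two corresponding points $Z_i$ are comparable; and the value of
$H$ on the remaining indices, with weights $(s/\xi_i)^{1/\gamma}$, is less
than $b$. Its probability is at least
$$a(s)\,\E\big[p(\nu)\,\P(s^{1/\gamma}T_\gamma<b\mid\nu)\big]\,,$$
where $a(s)>0$ is the probability of the first requirement. This is positive
for all small $s$. On this event $s<\xi_1$ and $H_{h_\gamma}(s)>1$, while
$H_h(s)<(1+b-2b)+b=1$. By~\eqref{eq:J}, $J(h)<J(h_\gamma)=c_\delta$.
\end{pf}

\begin{pr}\label{pr:tail}
As $x\to\infty$, $f(x)$ converges to a limit $M\in(0,1]$.
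\end{pr}

\begin{pf}
Let $M:=\limsup f$, which lies in $(0,1]$. Choose $b_j\to\infty$ so that
$f(b_j)\to M$ and $b_j^{1/j}f(b_j)\ge2$. The function $y^{1/j}f(y)$ is upper
semicontinuous and vanishes at $0+$, so it attains its maximum over $(0,b_j]$
at some $x_j$. Then $x_j\ge2^j$ and $f(x_j)\ge f(b_j)$, whence
$f(x_j)\to M$. By~\eqref{eq:above}, the profile $g_j$ of $L$ at $x_j$
satisfies $g_j\le h_{\gamma+1/j}$. By Helly's theorem we may pass to a
subsequence along which $g_j$ converges pointwise to a profile
$g\le h_\gamma$.

Fix $\gamma''\in(\gamma,\gamma')$. For all large $j$ and all $s<\xi_1$, the
indices $i\ge n$ contribute at most
$(s/\xi_n)^{1/\gamma''-1/\gamma'}s^{1/\gamma'}T_{\gamma'}$ to $H_{g_j}(s)$.
This tends to zero as $n\to\infty$, so $H_{g_j}(s)\to H_g(s)$ almost surely.
Apply the reverse Fatou lemma in~\eqref{eq:J}, with domination provided by
$h_{\gamma'}$. It gives $J(g)\ge\limsup J(g_j)=c_\delta$. Thus $g=h_\gamma$,
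by Lemma~\ref{lem:strict}.

If $0<y<1$ and $y^\gamma<\rho<1$, then $g_j(\rho)>y$ for large $j$, so
$u(x_jy)\ge u(x_j)/\rho$. Therefore $\liminf_jf(x_jy)\ge M$ for every
$y\in(0,1]$. Since $u$ is monotone, this bound is uniform over
$y\in[\theta,1]$ for each $\theta>0$. Lemma~\ref{lem:persist} with $b=x_j$
now gives $\liminf f\ge M$.
\end{pf}

\subsection{Thinning the leaves}

For $t\in(0,1]$, retain each leaf of $\tree$ independently with probability
$t$. Let $\widetilde L$ be the length of the LIS among the retained leaves,
and let $V:=t^{-\alpha}\widetilde L$. At an internal vertex, $V$
obeys~\eqref{eq:rec} with the same functional $H$ as $L$. By exchangeability
of a sample from $\mu$,
\begin{equation}\label{eq:pair}
\mbox{given $N=n$, the pair $(L,\widetilde L)$ has the law of $(L_n,L_B)$,}
\end{equation}
where $B$ is an independent Binomial$(n,t)$ variable. By~\eqref{eq:N}, the
number of retained leaves has generating function
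$1-t^{1/\delta}(1-s)^{1/\delta}$. It therefore equals $n\ge1$ with probability
$t^{1/\delta}\P(N=n)$. Since $\alpha\gamma=1/\delta$, we obtain
\begin{equation}\label{eq:V}
\P(V\ge x)=t^{1/\delta}u(xt^\alpha)=x^{-\gamma}f(xt^\alpha)\,.
\end{equation}
So $L$ and $V$ have asymptotically equal tails. The next result says that they
are large on essentially the same event.

\begin{pr}\label{pr:thin}
As $xt^\alpha\to\infty$, uniformly in $t\in(0,1]$,
$$\P\big(\mbox{exactly one of $L$ and $V$ is at least $x$}\big)=o(x^{-\gamma})\,.$$
\end{pr}

\begin{pf}
Let $Y:=\min(L,V)$ and $v_t(x):=\P(Y\ge x)$. Define
$$m:=\lim_{R\to\infty}\ \inf\{x^\gamma v_t(x):0<t\le1,\ xt^\alpha\ge R\}\le M\,.$$
By Proposition~\ref{pr:tail} and~\eqref{eq:V}, it suffices to prove $m=M$.

First, $m>0$. Suppose that $xt^\alpha\ge1$ and $n\ge Kx^{1/\alpha}$.
Then $nt\ge K$, so $B\ge nt/2$ with probability at least $1-4/K$. When this
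happens, Lemma~\ref{lem:persist} shows that both $n\,u(x)^\delta$ and
$B\,u(xt^\alpha)^\delta$ are at least $cK$. For a large constant $K$,
Lemma~\ref{lem:transfer} and~\eqref{eq:pair} give
$\P(Y\ge x\mid N=n)\ge1/2$. Hence
$v_t(x)\ge\frac12\P(N\ge Kx^{1/\alpha})\ge cx^{-\gamma}$.

Now let $(x,t)$ run through a sequence with $xt^\alpha\to\infty$ and
$x^\gamma v_t(x)\to m$, and let $h$ be the profile of $Y$ at $x$. Fix
$\theta\in(0,1)$ and $K>1$. By the definition of $m$, and because $m>0$, the
hypothesis of~\eqref{eq:below} eventually holds for $v_t$.
Hence~\eqref{eq:approx} gives $\liminf J(h)\ge\Phi(\gamma)=c_\delta$.
Let $Y_1,\ldots,Y_D$ be the values of $Y$ at the children of the root.
Monotonicity of $H$ gives $Y\ge H(Y_1,\ldots,Y_D)$. So, by
Proposition~\ref{pr:identity},
\begin{equation}\label{eq:defect}
\Delta:=\P\big(Y\ge x>H(Y_1,\ldots,Y_D)\big)
=\frac{v_t(x)^\delta}\delta\left(1-\frac{J(h)}{c_\delta}\right)
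=o(x^{-\delta\gamma})\,.
\end{equation}

Suppose that $m<M$. Choose $\eta\in(0,1)$ so small that
$$2b:=M-m-M\big((1-\eta)^{-\gamma}-1\big)>0\,.$$
Consider the disjoint events
$$E_1:=\{L\ge x,\ V<(1-\eta)x\}\,,\qquad E_2:=\{V\ge x,\ L<(1-\eta)x\}\,.$$
We have $\P(E_1)\ge u(x)-v_t(x)-\P((1-\eta)x\le V<x)$, and similarly for
$E_2$. By Proposition~\ref{pr:tail} and~\eqref{eq:V}, both probabilities
eventually lie between $bx^{-\gamma}$ and $x^{-\gamma}$.

Suppose that exactly one child of the root satisfies $E_1$, exactly one
satisfies $E_2$, their points $Z_i$ are incomparable, and the value of $H$ on
the $L$-values of the other children is less than $\eta x$. Then $L\ge x$ and
$V\ge x$ at the root. A chain contains at most one of the two special
children, so $H(Y_1,\ldots,Y_D)<(1-\eta)x+\eta x=x$. Thus the event
in~\eqref{eq:defect} occurs.

To bound the probability of this configuration, use~\eqref{eq:mix} with
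$\lambda=sx^\gamma$. Given $\nu$, the three classes of children form
independent Poisson processes. By Lemma~\ref{lem:max} and the representation
of the weights in the proof of Proposition~\ref{pr:identity}, the value of $H$
on the third class is stochastically at most $xs^{1/\gamma}T_\gamma$, given
$\nu$. Therefore
$$\Delta\ge\frac{x^{-\delta\gamma}}{c_\delta}\int_0^\infty(bse^{-s})^2\;
\E\big[(1-p(\nu))\,\P(s^{1/\gamma}T_\gamma<\eta\mid\nu)\big]\,s^{-1-\delta}\,ds\,.$$
The integral does not depend on $x$ or $t$, and it is positive because $p<1$
and $T_\gamma<\infty$. This contradicts~\eqref{eq:defect}.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{th:limit}]
The assertion about $\gs$ is part of Lemma~\ref{lem:Phi}. Let
$X_n:=L_n/n^\alpha$. By~\eqref{eq:tight} and Lemmas~\ref{lem:transfer}
and~\ref{lem:persist}, both $X_n$ and $1/X_n$ are tight. We show that $X_n$
is Cauchy in probability.

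For $1\le i\le j$, the first $i$ sample points are a uniformly random subset
of the first $j$. On average they contain a fraction $i/j$ of a given longest
chain of the larger set. Hence
\begin{equation}\label{eq:cont}
\E\,[\,1-L_i/L_j\,]\le1-i/j\,.
\end{equation}

Fix a small $\ee>0$, let $n\ge k\to\infty$, and put $t:=k/n$. Condition
$\tree$ on the event $n\le N\le(1+\ee)n$, which has probability at least
$c(\ee)n^{-1/\delta}$. For fixed $y>0$, apply Proposition~\ref{pr:thin} with
$x=yn^\alpha$. Here $xt^\alpha=yk^\alpha\to\infty$ and
$x^{-\gamma}=y^{-\gamma}n^{-1/\delta}$. So the conditional probability that
exactly one of $L/n^\alpha$ and $\widetilde L/k^\alpha$ is at least $y$ tends
to zero. The first of these variables is tight under the conditioning.
Letting $y$ range over a fine finite grid and using~\eqref{eq:pair}, we find
that
\begin{equation}\label{eq:close}
\frac{L_{N'}}{n^\alpha}-\frac{L_B}{k^\alpha}\to0\qquad\mbox{in probability.}
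\end{equation}
Here $N'$ has the conditional law of $N$, the variable $B$ is Binomial$(N',t)$
given $N'$, and the pair $(N',B)$ is independent of the sample.

We have $N'/n\in[1,1+\ee]$, and $B/k\in[1-\ee,1+2\ee]$ with probability
tending to one. By~\eqref{eq:cont} and Markov's inequality, the ratios
$L_{N'}/L_n$ and $L_B/L_k$ are both $1+O(\sqrt\ee)$ outside an event of
probability $O(\sqrt\ee)+o(1)$. Combining this with~\eqref{eq:close} and
tightness, and letting $\ee\downarrow0$, shows that $X_n-X_k\to0$ in
probability.

Thus $X_n$ has a limit $X$ in probability, and $0<X<\infty$ by tightness.
A permutation of finitely many sample points changes only finitely many of
the $L_n$, so it does not change $X$. The Hewitt--Savage law, applied
conditionally on $\mu$, shows that $X$ is a function of $\mu$.
\end{pf}

\section{Examples}
\label{sec:examples}

\begin{pf}[Proof of Theorem~\ref{th:examples}(i)]
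Here $T_\gamma$ equals $\Sigma$ with probability $p$ and $w_1$ otherwise, so
$\Phi=p\,\Phi_+$ on $(0,1)$. As $\Gamma(1-\delta)<0$, Lemma~\ref{lem:sum}
shows that $\Phi(\gamma)\to\infty$ as $\gamma\uparrow1$. Hence
$1/\delta<\gs<1$ and the pair is regular. The equation
$p\,\Phi_+(\gs)=c_\delta$ is~\eqref{eq:explicit}.
\end{pf}

For Lebesgue measure, finiteness of $T_\gamma$ for $\gamma<2$ is due to Hambly
and Martin~\cite{HM}. We need a moment bound, and also divergence at
$\gamma=2$, and we prove both directly. Much finer estimates for Poisson last
passage percolation with general weights are given in~\cite{BSV}.

\medskip
\begin{pf}[Proof of Theorem~\ref{th:examples}(ii)]
Let $\gamma_c:=\min(2,1/(\delta-1))$ and take $1/\delta\le\gamma<\gamma_c$,
so that $1\le r<4$ and $\beta<1$. Let $\ell_j$ be the size of the longest
chain with indices in $[2^j,2^{j+1})$. The union bound
$\P(\ell_j\ge k)\le\binom{2^j}k/k!$ gives
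$(\E\ell_j^4)^{1/4}\le C2^{j/2}$. We have $T_\gamma\le w_1+U$, where
$U:=\sum_{j\ge1}w_{2^j}\ell_j$. Hence
$$T_\gamma^r-w_1^r\le C\big(w_1^{r-1}U+U^r\big)\,.$$
The $\ell_j$ are independent of the weights. By~\eqref{eq:moments} and
Minkowski's inequality, both $\E[w_1^{r-1}U]$ and $(\E U^r)^{1/r}$ are at most
$C\sum_j2^{j/2-j/\gamma}<\infty$. So $\Phi$ is finite on $(0,\gamma_c)$.

Next, $T_2=\infty$ almost surely. Indeed, place $k$ squares of side $1/k$
along the increasing diagonal. Chains in these squares can be concatenated,
and by Poisson scaling their last passage times are independent copies of
$T_2/k$. Letting $k\to\infty$, the weak law of large numbers gives
$T_2\ge\E T_2$ almost surely, whether or not the mean is finite. A finite mean
would force $T_2$ to be constant, which is impossible because $T_2\ge w_1$ is
unbounded.

Together with~\eqref{eq:infinite}, this gives $\Phi(\gamma_c)=\infty$. By
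left-continuity $\gs<\gamma_c$, so the pair is regular. Finally, fix
$\gamma\in(1,2)$ and let $\delta\downarrow1$. The bound on $\Phi(\gamma)$
obtained from~\eqref{eq:moments} stays bounded, while $c_\delta\to\infty$.
Thus $\gamma\le\gs<2$ eventually, which proves $\alpha\to1/2$.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{th:examples}(iii)]
Fix $\gamma\in(1/2,1)$, so that $1<r<2$ for $\delta$ near $2$. Let
$U:=\sum_{i\ge3}w_i$, and let $E$ be the event that $Z_1$ and $Z_2$ are
comparable. On $E$ we have $\Sigma-U\le T_\gamma\le\Sigma$, and on its
complement $w_1\le T_\gamma\le w_1+U$. Therefore
$$\big|T_\gamma^r-w_1^r-\one_E\,(\Sigma^r-w_1^r)\big|
\le r\,\Sigma^{r-1}U\le4w_1^{r-1}U+2U^r\,.$$
For $n\ge3$ the estimates following~\eqref{eq:moments} are uniform as
$\delta\uparrow2$, so the right side has bounded expectation. Thus
$\Phi(\gamma)=p\,\Phi_+(\gamma)+O(1)$. Since $c_\delta\to\infty$,
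$$\frac{\Phi(\gamma)}{c_\delta}\to
\Psi(\gamma):=p\left(1-\frac{\Gamma(1-\gamma)^2}{\Gamma(1-2\gamma)}\right).$$
On $(1/2,1)$ the function $\Psi$ is continuous and runs from $p$ to $\infty$.
It is strictly increasing, because $\Psi(\gamma)/\gamma$ is nondecreasing by
Lemma~\ref{lem:Phi}. So $\gs$ converges to the unique root of $\Psi=1$ in
$(1/2,1)$. In particular $\gs<1$ eventually, which implies regularity because
$\Phi$ is finite on $(0,1)$. The duplication formula
$\Gamma(1-2\gamma)=4^{-\gamma}\pi^{-1/2}\,\Gamma(\frac12-\gamma)\Gamma(1-\gamma)$
turns $\Psi(1/(2\alpha))=1$ into~\eqref{eq:brownian}.
\end{pf}

\section{Further remarks and questions}
\label{sec:questions}

The convergence in Theorem~\ref{th:limit} is in probability. In the Brownian
case it is almost sure and the limit is not constant~\cite{ABBDS}. We expect
both statements to hold here, but have not proved them.

Theorem~\ref{th:main} does not require the LIS of a sample from $\nu$ to have
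an exponent of its own. Regularity is used only for the scaling limit. If
$\Phi$ jumps to infinity at $\gs$, then~\eqref{eq:tight} still shows that
$L_n/n^\alpha$ is tight. Can it tend to zero?

Our results concern samples from the permuton. The LIS is not continuous under
permuton convergence, so they do not transfer automatically to the uniform
permutations of~\cite{universal} that converge to $\mu$. Such a transfer
should require control of the increasing subsequences of the simple
permutations in the family, beyond their convergence to $\nu$.

Finally, for Lebesgue $\nu$ the exponent tends to $1/2$ at $\delta=1$ and to
$\alpha_B(1/2)$ at $\delta=2$. Is it monotone in between? Is there a closed
form for $\Phi$, as there is for $\Phi_+$?

\end{document}
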